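\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Constant mean curvature in covering spaces]{Closed hypersurfaces of constant mean curvature in covering spaces above the Cheeger constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an infinite covering of a closed Riemannian manifold of dimension between $3$ and $7$. We prove that $M$ contains a closed, almost embedded hypersurface of constant mean curvature $c$ for almost every $c$ larger than its Cheeger constant. There is no assumption on the curvature or on the fundamental group, and the covering need not be regular. For a general manifold of bounded geometry, the same holds in one of its pointed limits.

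The threshold cannot be lowered in general, and the word ``almost'' cannot be removed. In each of these dimensions we construct a covering of a torus, with Cheeger constant $0$, in which a positive value of the mean curvature is missed.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with closed solutions $\Sigma$ of the equation
\begin{equation}\label{eq:cmc}
H_\Sigma=c
\end{equation}
in a complete noncompact Riemannian manifold $(M^{n+1},g)$. Here $c>0$ is given and $H_\Sigma$ is the sum of the principal curvatures. Throughout, ambient manifolds are connected and orientable, and $3\le n+1\le 7$. If $\Sigma=\partial\Omega$, then \eqref{eq:cmc} is the Euler--Lagrange equation of
\[
\A^c(\Omega)=|\partial\Omega|-c\,|\Omega|.
\]
This functional takes negative values exactly when $c$ exceeds the Cheeger constant
\[
h(M)=\inf\Big\{\frac{|\partial\Omega|}{|\Omega|}:\ \emptyset\ne\Omega\subset M\text{ smooth, open and bounded}\Big\}.
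\]
So $c>h(M)$ is the range in which one expects a mountain pass solution.

In closed manifolds the problem was solved by Zhou and Zhu \cite{ZZ1,ZZ2}. For every $c>0$ they find a solution which is \emph{almost embedded}, meaning that its sheets may touch but do not cross. Their theory has been extended to some noncompact settings: asymptotically flat manifolds \cite{Maz}, manifolds of finite volume \cite{Str,CDLZZ}, and prescribed functions which are nonpositive outside a compact set \cite{Str}. These works rely on a special behavior at infinity. They do not apply to a general covering of a closed manifold, where the volume is infinite and the geometry does not simplify at infinity. Lifting a solution from the base does not help either, since the lift need not have a compact component.

Two classical methods are available in covering spaces. Perturbation of small geodesic spheres gives solutions for large $c$, see \cite{PX}. Minimization of area at fixed volume gives solutions when the isometry group is cocompact \cite{Mor}, or in limit manifolds when the geometry is bounded \cite{Nar}; see \cite{GN} for periodic media. But then $c$ is a Lagrange multiplier, and whole intervals of values might be skipped. A complete answer is known for homogeneous manifolds diffeomorphic to $\R^3$: Meeks, Mira, P\'erez and Ros \cite{MMPR} proved that immersed spheres solving \eqref{eq:cmc} exist if and only if $c>h(M)$. For curves in the universal covering of a surface, the analogous problem concerns contractible closed magnetic geodesics. These exist for almost every energy below Ma\~n\'e's critical value \cite{Con,Mer}.

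Our main result treats arbitrary coverings and arbitrary metrics. By a \emph{$c$-domain} we mean an open set whose boundary is smooth, almost embedded, and has mean curvature $c$ with respect to the outer normal (Definition \ref{def:domain}).

\begin{thm}\label{thm:cover}
Let $M$ be a noncompact Riemannian covering of a closed manifold, or a noncompact manifold with cocompact isometry group. Then, for almost every $c>h(M)$, $M$ contains a bounded $c$-domain of index at most $1$.
\end{thm}

For instance, if $M$ is a regular covering with amenable deck group, then $h(M)=0$ and almost every $c>0$ occurs. The threshold is sharp in hyperbolic space, where $h=n$ and \eqref{eq:cmc} has no closed solution for $c\le n$.

Theorem \ref{thm:cover} follows from a quantitative statement which involves no symmetry. We say that $M$ has \emph{bounded geometry} if its injectivity radius is positive and each covariant derivative of its curvature, of order $\ge0$, is bounded. A \emph{limit of $M$} is a smooth pointed limit of $(M,g,x_j)$ for some sequence $x_j\in M$; in particular $M$ is a limit of itself. Define
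\[
V(c)=\inf\big\{|\Omega|:\ \Omega\text{ a bounded $c$-domain of index}\le1\text{ in a limit of }M\big\},
\]
with $\inf\emptyset=+\infty$. Let $W(c)$ be the mountain pass level of $\A^c$, defined in \eqref{eq:W}. It is finite for $c>h(M)$.

\begin{thm}\label{thm:bg}
Let $M$ be complete, noncompact and of bounded geometry. For every $c_0>h(M)$, the upper Lebesgue integral of $V$ satisfies
\begin{equation}\label{eq:main}
\int_{c_0}^{\infty}V(c)\,dc\le W(c_0).
\end{equation}
In particular $V(c)<\infty$ for almost every $c>h(M)$.
\end{thm}

Concentric balls show that \eqref{eq:main} is an equality in Euclidean and hyperbolic space. The proof has the following ingredients.

\begin{itemize}
\item We place a large piece of $M$ inside a closed manifold and apply the min-max theorem of Zhou \cite{Zhou}. The solution might sit in the artificial part of that manifold. To prevent this, we weight the area by a factor which grows very slowly outside a ball of radius $\rho$.

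\item The min-max level is monotone in both $c$ and $\rho$, so we can use Struwe's monotonicity trick \cite{Stru}. The derivative in $c$ controls the volume, and the derivative in $\rho$ controls the area outside the ball. Monotonicity in $c$ was used for parametrized surfaces in closed $3$-manifolds in \cite{CZ,GL}, and monotonicity in a cut-off radius was used in \cite{Maz}. We need the bounds to be uniform along a subsequence of the approximating problems, for almost every $c$. This refinement of the trick is due to Bellazzini and Ruiz \cite{BR}.

\item We show by a Sard-type argument that, for almost every value of the parameters, \emph{every} solution at the min-max level computes the derivatives of that level. This lets us use the min-max theorem, with its index bound, exactly as stated. A related formula along generic paths of metrics is proved in \cite{MNS}; our family is not generic.
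\end{itemize}

It is natural to ask whether Theorem \ref{thm:cover} holds for every $c>h(M)$, as it does in closed manifolds. The answer is negative.

\begin{thm}\label{thm:counter}
In each dimension $3\le n+1\le7$ there is a smooth metric on the torus $T^{n+1}$ with a $\Z^2$-covering $M$ such that $h(M)=0$, but $M$ contains no bounded $1$-domain and no closed embedded hypersurface of constant mean curvature $1$.
\end{thm}

No bound on the index or on the topology is assumed here. In the example, two stable parallel hypersurfaces of mean curvature $1$ bound a slab on which area and volume balance exactly. Such a slab can be lengthened at no cost in $\A^1$.

We do not know whether the solutions in Theorem \ref{thm:cover} can be chosen embedded, nor whether a value can be missed when $M$ is simply connected.

Section 2 contains definitions and the results we quote. The approximating problems are set up in Section 3, and the uniform bounds are proved in Section 4. Theorems \ref{thm:cover} and \ref{thm:bg} are proved in Section 5, and Theorem \ref{thm:counter} in Section 6. The Appendix contains the construction of a function of one variable needed for the example.

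\section{Preliminaries}

\noindent{\bf Notation.} We write $|\cdot|$ for volume or area. The mean curvature with respect to a unit normal $\nu$ is $H=\operatorname{div}_\Sigma\nu$, and $A$ is the second fundamental form. For a function $k$ we put $\A^k(\Omega)=|\partial\Omega|-\int_\Omega k$. We refer to \cite{Sim} for varifolds, the monotonicity formula and Allard's theorem.

\begin{definition}\label{def:domain}
Let $k$ be a smooth positive function. An open set $\Omega$ with nonempty boundary is a \emph{$k$-domain} if near each boundary point, in suitable coordinates $(y,y_{n+1})$, it equals
\[
\{y_{n+1}<u_1(y)\}\quad\text{or}\quad\{y_{n+1}<u_1(y)\}\cup\{y_{n+1}>u_2(y)\},\qquad u_1\le u_2,
\]
where each graph is smooth and has mean curvature $k$ with respect to the outer normal $\nu$. We regard $\Sigma=\partial\Omega$ as an immersed hypersurface. For a compactly supported ambient vector field $X$, put $\varphi=g(X,\nu)$ and
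\[
Q(X)=\int_\Sigma|\nabla\varphi|^2-\big(|A|^2+\operatorname{Ric}(\nu,\nu)+\partial_\nu k\big)\varphi^2.
\]
The \emph{index} of $\Omega$ is the largest dimension of a space of such fields on which $Q$ is negative definite. We call $\Omega$ \emph{stable} in an open set if $Q\ge0$ for the fields supported there.
\end{definition}

\begin{remark}\label{rem:sheets}
Suppose that two sheets $u_1\le u_2$ have mean curvature $k>0$ with respect to the normals pointing out of the layer between them. Then they cannot touch, since comparison at a contact point would give $k\le-k$. Hence, among ordered sheets of mean curvature $k$ with alternating orientations, at most two pass through a point, and they are arranged as in Definition \ref{def:domain}. Their contact set has measure zero, again because $k\ne-k$.
\end{remark}

A path of sets of finite perimeter is called \emph{continuous} if it is continuous in the $\mathbf F$-topology: the sets vary continuously in $L^1$, and their boundaries as varifolds. This topology does not depend on the metric. We define
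\begin{equation}\label{eq:W}
W(c)=\inf_\Phi\max_{s\in[0,1]}\A^c(\Phi(s)),
\end{equation}
where $\Phi$ runs over the continuous paths, each contained in some compact subset of $M$, with $\Phi(0)=\emptyset$ and $\A^c(\Phi(1))<0$. If $c>h(M)$, such a path is given by the sublevel sets of a Morse function on a smooth domain with $\A^c<0$.

Now let $\Phi_0$ be a continuous path in a closed manifold $N$. Let $\Pi$ be the set of sequences $(\Phi_i)$ of continuous paths which are joined to $\Phi_0$ by $L^1$-continuous homotopies whose endpoints converge uniformly, in the $\mathbf F$-topology, to those of $\Phi_0$ as $i\to\infty$. The following is a special case of \cite[Theorems 1.7 and 3.6]{Zhou}, combined with Remark \ref{rem:sheets}.

\begin{thm}[Zhou]\label{thm:zhou}
Let $k$ be a positive Morse function on a closed Riemannian manifold $N^{n+1}$. Suppose that
\[
L:=\inf_{(\Phi_i)\in\Pi}\limsup_{i\to\infty}\max_s\A^k(\Phi_i(s))>\max\{\A^k(\Phi_0(0)),\A^k(\Phi_0(1)),0\}.
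\]
Then there is a $k$-domain $\Omega\subset N$ of index at most $1$ with $\A^k(\Omega)=L$.
\end{thm}

We also need a compactness property, of which several versions are known \cite{ZZ1,Zhou,BST}. We include the argument for ours.

\begin{lem}\label{lem:compact}
Let $g_j\to g$ and $k_j\to c>0$ smoothly on compact subsets of a manifold $U$. Let $\Omega_j$ be $k_j$-domains for $g_j$, in open sets exhausting $U$, with index at most $1$ and locally uniformly bounded boundary area. Suppose that $o_j\in\partial\Omega_j$ and $o_j\to o\in U$. Then a subsequence converges in $L^1_{loc}$ to a $c$-domain $\Omega$ of index at most $1$ with $o\in\partial\Omega$, and the boundaries converge as varifolds.

If the $\Omega_j$ are stable, the convergence is smooth, and each oriented sheet of $\partial\Omega$ is the limit of exactly one sheet.
\end{lem}

\begin{proof}
By the monotonicity formula, the area ratios of $\Sigma_j=\partial\Omega_j$ are locally bounded above and away from zero. We pass to a subsequence along which the sets and the varifolds converge. The support of the limit varifold contains $o$.

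If $\Omega_j$ is stable in a small ball $B_s(y)$ with $y\in\Sigma_j$, then
\begin{equation}\label{eq:curv}
|A|(y)\le C/s,
\end{equation}
locally uniformly in $y$ and $j$. Indeed, otherwise the usual blow-up gives a complete nonflat minimal hypersurface of $\R^{n+1}$ with Euclidean area growth. It is embedded, possibly with multiplicity, because touching minimal sheets coincide. Stability under ambient fields passes to this limit, contradicting \cite{SS}.

Since the index is at most $1$, $\Omega_j$ is stable in one of any two disjoint open sets. So, along a subsequence, either the curvatures are locally bounded, or $\Omega_j$ is unstable in balls shrinking to a point $y_0$. In the second case $\Omega_j$ is eventually stable in each relatively compact open subset of $U\setminus\{y_0\}$. Away from $y_0$ the sheets converge smoothly, and Remark \ref{rem:sheets} shows that the limit is a $c$-domain there, with each oriented sheet covered once.

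It remains to study the limit hypersurface $\Sigma$ at $y_0$. By \eqref{eq:curv}, $|A|\le C/d(\cdot,y_0)$ on $\Sigma$. Thus every tangent cone at $y_0$ is smooth, embedded and stable away from the vertex, and so it is a hyperplane with multiplicity \cite{Simons}. In each small annulus around $y_0$, $\Sigma$ therefore consists of finitely many graphs, which are single valued because the sheets are ordered. Hence each end of $\Sigma$ at $y_0$ has density one and bounded mean curvature. By Allard's theorem and elliptic regularity it extends smoothly across $y_0$, and Remark \ref{rem:sheets} applies there too.

Finally, a point has zero capacity in $\Sigma$. A two-dimensional negative space for $\Omega$ could thus be cut off near $y_0$, and it would then be negative for $\Omega_j$ with $j$ large.
\end{proof}

\section{The variational approach in closed manifolds}

In this section and the next, $M$ is as in Theorem \ref{thm:bg}. Fix $h(M)<c_0<c_1$ and a path $\Phi_0$ admissible for $W(c_0)$. Put
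\[
W_0=\max_s\A^{c_0}(\Phi_0(s)).
\]
By bounded geometry, $M$ has a cover of bounded multiplicity by balls $B_i$ of a fixed radius $\le1/2$, uniformly bi-Lipschitz to a Euclidean ball. Smoothing the distance from a point with a uniform partition of unity, and rescaling, we get a smooth proper function $r:M\to[0,\infty)$ with
\[
|\nabla r|\le1,\qquad\sup|\nabla^l r|<\infty\quad\text{for all }l\ge1.
\]
Fix a smooth function $\psi$ with $\psi=0$ on $(-\infty,0]$, $0\le\psi'\le1$, and $\psi'=1$ on $[1,\infty)$.

Let $j\ge2$ be an integer so large that $\Phi_0$ is contained in $\{r<j\}$. Set
\[
J=[j,j+j^3],\qquad R=2j+j^3.
\]
Let $N$ be the double of a compact connected smooth domain $D\subset M$ whose interior contains $\{r\le R+2\}$. Extend $g$ and $r$ smoothly from one copy of $D$ to $N$, with $r>R+2$ outside $D$. No estimate on these extensions will be needed. For $\rho\in J$ define
\[
w_\rho=\exp\big(\psi(r-\rho)/j\big)\ge1.
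\]

Choose a smooth $\eta_0:N\to(0,1]$ with $\eta_0=1$ on $\{r\le R\}$ and $\int_{\{r>R+1\}}\eta_0\le1/j$. Embed $N$ in a Euclidean space. For each $\rho$, the function $\log\eta_0-\frac{n+1}{n}\log w_\rho+\ell$ is Morse for almost every affine function $\ell$. By Fubini's theorem we can fix $\ell$, with $\ell\ge0$ on $N$ and $\|\ell\|_{C^j(N)}\le1/j$, for which this holds for almost every $\rho\in J$. Put $\eta=\eta_0e^\ell\le2$ and
\[
E_{c,\rho}(\Omega)=\int_{\partial\Omega}w_\rho-c\int_\Omega\eta,\qquad\Omega\subset N.
\]
This is the functional $\A^{k_{c,\rho}}$ for the metric $g_\rho$, where
\[
g_\rho=w_\rho^{2/n}g,\qquad k_{c,\rho}=c\,\eta\,w_\rho^{-(n+1)/n}.
\]
A $k_{c,\rho}$-domain for $g_\rho$ will be called a \emph{solution at $(c,\rho)$}. Let $L_j(c,\rho)$ be the min-max level of $E_{c,\rho}$ over the class $\Pi$ of $\Phi_0$. This class does not depend on $(c,\rho)$.

\begin{prop}\label{prop:level}
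There is $a_0>0$ such that, for all large $j$, the following hold on $[c_0,c_1]\times J$:
\begin{enumerate}
\item $a_0\le L_j\le W_0$;
\item $L_j$ is Lipschitz, and nonincreasing in each variable;
\item for almost every $(c,\rho)$ there is a solution $\Omega$ of index at most $1$ with $E_{c,\rho}(\Omega)=L_j(c,\rho)$.
\end{enumerate}
\end{prop}

\begin{proof}
Along $\Phi_0$ we have $E_{c,\rho}\le\A^{c_0}$. This gives the upper bound, and shows that $E_{c,\rho}\le0$ at both endpoints.

Let $K\subset D$ be the union of the balls $B_i$ which meet $\{r\le R+1\}$. If $v=|\Omega\cap K|\le\frac12\inf_i|B_i|$, we may add up the relative isoperimetric inequalities in these balls. This gives $|\partial\Omega|\ge\gamma v^{n/(n+1)}$, with $\gamma>0$ depending only on $M$. Hence
\[
E_{c,\rho}(\Omega)\ge\gamma v^{n/(n+1)}-2c_1v-2c_1/j.
\]
Fix such a $v<|\Phi_0(1)|$, so small that $2a_0:=\gamma v^{n/(n+1)}-2c_1v>0$. In any sequence in $\Pi$, all but finitely many paths contain a set with $|\Omega\cap K|=v$. This proves (1) for large $j$.

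The monotonicity of $L_j$ follows from that of $E_{c,\rho}$. Moreover, with $d=|\rho-\rho'|/j$,
\[
E_{c,\rho}\le e^dE_{c,\rho'}+(e^d-1)c_1\int_N\eta,\qquad|E_{c,\rho}-E_{c',\rho}|\le|c-c'|\int_N\eta.
\]
This gives (2). Finally, $k_{c,\rho}$ is Morse for almost every $\rho$, so (3) follows from Theorem \ref{thm:zhou}.
\end{proof}

\section{Uniform bounds for the approximating solutions}

The aim of this section is the following result.

\begin{prop}\label{prop:bounds}
There is a measurable function $\Theta\ge0$ with $\int_{c_0}^{c_1}\Theta\le W_0$ and the following property. For almost every $c\in(c_0,c_1)$ there are, along a subsequence $j\to\infty$, radii $\rho_j\in J$ and solutions $\Omega_j$ at $(c,\rho_j)$ such that:
\begin{enumerate}
\item $\Omega_j$ has index at most $1$, and $a_0\le E_{c,\rho_j}(\Omega_j)\le W_0$;
\item $\displaystyle\limsup_{j\to\infty}\Big(\int_{\Omega_j}\eta+j\int_{\partial\Omega_j\cap\{r\ge\rho_j+1\}}w_{\rho_j}\Big)\le\Theta(c)<\infty$.
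\end{enumerate}
\end{prop}

\subsection{The derivative of a critical level}

We begin in finite dimensions. For smooth $L$ the next lemma is a consequence of Sard's theorem. To allow any $L$ we adapt the proof of that theorem in \cite{Mil}.

\begin{lem}\label{lem:sard}
Let $f(\tau,\xi)$ be smooth on an open subset of $\R\times\R^d$, and let $L$ be a real function on an open interval. Call $(\tau,\xi)$ \emph{bad} if
\[
\nabla_\xi f(\tau,\xi)=0,\qquad f(\tau,\xi)=L(\tau),
\]
and $L'(\tau)$ exists and differs from $\partial_\tau f(\tau,\xi)$. Then the projection of the bad set to the $\tau$-axis has measure zero.
\end{lem}

\begin{proof}
Call a point \emph{flat} if all $\xi$-derivatives of $f$ of orders $1,\dots,d$ vanish there. The flat bad points are covered by countably many sets $B$ of the following kind. The set $B$ consists of flat bad points in a compact box $I\times Y$, and there are rationals $a<b$ such that
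\[
\partial_\tau f\le a\ \text{ on }I\times Y,\qquad\frac{L(\tau')-L(\tau)}{\tau'-\tau}\ge b\ \text{ for }(\tau,\xi)\in B,\ \tau'\in I\setminus\{\tau\},
\]
or the same holds for $(-f,-L)$. If $(\tau,\xi),(\tau',\xi')\in B$ and $\tau<\tau'$, Taylor's formula gives, in the first case,
\[
b(\tau'-\tau)\le f(\tau',\xi')-f(\tau,\xi)\le a(\tau'-\tau)+C|\xi-\xi'|^{d+1}.
\]
In both cases $|\tau-\tau'|\le C|\xi-\xi'|^{d+1}$. Dividing $Y$ into cubes of side $\delta$, we see that the projection of $B$ has outer measure $O(\delta^{-d}\delta^{d+1})$. Hence it is null.

This settles the case $d=0$, and we continue by induction. A bad point which is not flat belongs to one of the sets $\{\partial_\xi^\alpha f=0,\ \partial_{\xi_i}\partial_\xi^\alpha f\ne0\}$. Each of these is a countable union of smooth graphs $\xi_i=\phi(\tau,\hat\xi)$, where $\hat\xi\in\R^{d-1}$. Let $\hat f(\tau,\hat\xi)$ be the restriction of $f$ to such a graph. Where $\nabla_\xi f=0$ we have $\nabla_{\hat\xi}\hat f=0$ and $\partial_\tau\hat f=\partial_\tau f$. So bad points of $f$ on the graph are bad for $\hat f$, and the induction hypothesis applies.
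\end{proof}

\begin{lem}\label{lem:derivative}
Fix $j$. For almost every $(c,\rho)$, every solution $\Omega$ at $(c,\rho)$ with $E_{c,\rho}(\Omega)=L_j(c,\rho)$ satisfies
\begin{equation}\label{eq:derivative}
-\partial_cL_j=\int_\Omega\eta,\qquad-\partial_\rho L_j=\frac1j\int_{\partial\Omega}\psi'(r-\rho)\,w_\rho.
\end{equation}
\end{lem}

\begin{proof}
Write $\tau=(c,\rho)$. Let $\Omega_*$ be a solution at $\tau_*$, with boundary immersion $\iota:\Sigma\to N$ and outer normal $\nu$. For small $u\in C^{2,\alpha}(\Sigma)$ put $\iota_u=\exp_\iota(u\nu)$. Let $n_u(y)$ be the signed number of times that the homotopy $\iota_{su}$, $0\le s\le1$, covers $y\in N$. Define
\[
\mathcal E(\tau,u)=\int_{\iota_u}w_\rho-c\int_N(1_{\Omega_*}+n_u)\,\eta.
\]
This functional is smooth. Its $L^2$-gradient in $u$ is a smooth map into $C^{0,\alpha}(\Sigma)$, whose linearization at $(\tau_*,0)$ is elliptic and self-adjoint. Let $\R^d$ be its kernel. The Lyapunov--Schmidt reduction gives a smooth map $u(\tau,\xi)$, $\xi\in\R^d$, whose values include all small critical points of $\mathcal E(\tau,\cdot)$ for $\tau$ near $\tau_*$. At those critical points, $f(\tau,\xi)=\mathcal E(\tau,u(\tau,\xi))$ satisfies $\nabla_\xi f=0$ and $\nabla_\tau f=\nabla_\tau\mathcal E$.

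Let $\Omega$ be a solution at a nearby $\tau$. Suppose that it is $L^1$-close to $\Omega_*$, and that its boundary immersion and normal are $C^\infty$-close to $(\iota,\nu)$. After reparametrization, its boundary is $\iota_u$ for a small critical point $u$. The integer valued function $1_\Omega-1_{\Omega_*}-n_u$ has zero distributional gradient and small $L^1$-norm, so it vanishes. Hence $\mathcal E(\tau',u)=E_{\tau'}(\Omega)$ for all $\tau'$.

There are countably many diffeomorphism types of $\Sigma$, and for each one the data $(\tau,\iota,\nu,1_\Omega)$ lie in a separable metric space. Thus countably many functions $f$ account for all solutions. For each $f$, consider the set of $\tau$ for which some $\xi$ satisfies $\nabla_\xi f=0$ and $f=L_j$, while $\partial_cL_j$ exists and differs from $\partial_cf$. This set is measurable, being the projection of a Borel set. By Lemma \ref{lem:sard} and Fubini's theorem it is null. The same applies to $\partial_\rho$. Since $L_j$ is differentiable almost everywhere, \eqref{eq:derivative} follows.
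\end{proof}

\subsection{Proof of Proposition \ref{prop:bounds}}

Define
\[
\Theta_j(c)=\frac1{j^3}\int_J\big(-\partial_cL_j-j^2\,\partial_\rho L_j\big)\,d\rho\ge0.
\]
By Proposition \ref{prop:level},
\[
\int_{c_0}^{c_1}\Theta_j\le W_0+\frac{(c_1-c_0)W_0}{j}.
\]
By Fatou's lemma, $\Theta=\liminf_j\Theta_j$ has integral at most $W_0$, and so it is finite almost everywhere.

For almost every $c$ and all large $j$, Proposition \ref{prop:level} (3) and Lemma \ref{lem:derivative} hold for almost every $\rho\in J$. Among these radii choose $\rho_j$ at which the integrand defining $\Theta_j(c)$ does not exceed its mean. By \eqref{eq:derivative}, the expression in (2) is at most $\Theta_j(c)$ for the corresponding solution. It remains to take a subsequence with $\Theta_j(c)\to\Theta(c)$. \qed

\section{Proof of Theorems \ref{thm:cover} and \ref{thm:bg}}

\subsection{Proof of Theorem \ref{thm:bg}}

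Take $c$, $\rho_j$ and $\Omega_j$ as in Proposition \ref{prop:bounds}. Then
\[
a_0\le\int_{\partial\Omega_j}w_{\rho_j}=E_{c,\rho_j}(\Omega_j)+c\int_{\Omega_j}\eta\le W_0+c\,\Theta(c)+o(1).
\]
The part of this integral over $\{r\ge\rho_j+1\}$ is $O(1/j)$. So for large $j$ there is a point $x_j\in\partial\Omega_j$ with $r(x_j)<\rho_j+1$.

The ball $B_{j-1}(x_j)$ lies in $\{r\le R\}$, and hence it is a ball of $M$. For fixed $s$ we have $0\le\psi(r-\rho_j)\le s+1$ on $B_s(x_j)$, and the derivatives of this function are bounded there independently of $j$. Consequently $w_{\rho_j}\to1$ and $\eta\to1$ on $B_s(x_j)$, with all derivatives.

By the Cheeger--Gromov compactness theorem, a subsequence of $(M,g,x_j)$ converges to a limit $(M_\infty,g_\infty,x_\infty)$ of bounded geometry. Along it, $g_{\rho_j}\to g_\infty$ and $k_{c,\rho_j}\to c$. Lemma \ref{lem:compact} yields a $c$-domain $\Omega\subset M_\infty$ of index at most $1$, with
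\[
x_\infty\in\partial\Omega,\qquad|\Omega|\le\Theta(c),\qquad|\partial\Omega|\le W_0+c\,\Theta(c).
\]
By the monotonicity formula, every unit ball centered on $\partial\Omega$ contains a definite amount of area. Hence $\partial\Omega$ is compact. A point of $\Omega$ at distance more than $1$ from $\partial\Omega$ is the center of a unit ball contained in $\Omega$. Since $|\Omega|<\infty$, it follows that $\Omega$ is bounded.

Thus $V\le\Theta$ almost everywhere on $(c_0,c_1)$, and the upper integral of $V$ over that interval is at most $W_0$. Letting $c_1\to\infty$ and taking the infimum over $\Phi_0$, we obtain \eqref{eq:main}. \qed

\subsection{Proof of Theorem \ref{thm:cover}}

In both cases $M$ has bounded geometry. By Theorem \ref{thm:bg}, it suffices to show that every ball in a limit $M_\infty=\lim(M,x_j)$ is isometric to an open subset of $M$. If the isometry group is cocompact, then $M_\infty$ is isometric to $M$.

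Let $M$ cover a closed manifold $X$, with universal covering $\widetilde X$. Moving the $x_j$ a bounded distance, we may assume that they lie over one point of $X$. Then $(M,x_j)=(\widetilde X/\Lambda_j,[\tilde x])$ for a fixed $\tilde x$ and subgroups $\Lambda_j\subset\pi_1(X)$. Along a subsequence, each element of $\pi_1(X)$ belongs either to all but finitely many $\Lambda_j$, or to only finitely many. The elements of the first kind form a subgroup $\Lambda$.

The ball $B_s(x_j)$ is determined by the elements of $\Lambda_j$ which move $\tilde x$ by at most $2s$, and $\pi_1(X)$ has finitely many such elements. So for large $j$ this ball is isometric to the corresponding ball of $\widetilde X/\Lambda$. Therefore $M_\infty=\widetilde X/\Lambda$, and the claim follows. \qed

\section{Proof of Theorem \ref{thm:counter}}

\subsection{The metric and its invariant solutions}

Let $m(x)$ and $q(x)$ be smooth, positive and $P$-periodic. On $\R_t\times\R_x\times\R^{n-1}_z$ consider
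\[
g=\frac{dt^2}{m^2q^2}+\frac{dx^2}{m^2}+b^2|dz|^2,\qquad b^{n-1}=m^2q.
\]
Let $M_\e$ be the quotient by the translations in $z$ by $\e\Z^{n-1}$. It is a $\Z^2$-covering of a torus, and large boxes show that $h(M_\e)=0$. The volume form is $dt\,dx\,dz$. With $\kappa=(mb)^{-2}$, the area elements of graphs $t=u(x,z)$ and $x=x(t,z)$ are
\begin{equation}\label{eq:area}
m\sqrt{q^2+u_x^2+\kappa|u_z|^2},\qquad m\sqrt{1+q^2x_t^2+\kappa|x_z|^2}.
\end{equation}

A $z$-invariant hypersurface of mean curvature $1$ is described by a curve in the $(x,t)$-plane, which we orient with the domain on its right. By \eqref{eq:area}, in a suitable parameter this curve solves
\begin{equation}\label{eq:ode}
\dot x=\frac{\cos\theta}{q},\qquad\dot t=\sin\theta,\qquad\dot\theta=-\frac{1+m'\sin\theta}{mq}.
\end{equation}
Here $\cos\theta$ has the sign of $g(\nu,\partial_t)$. The quantity $p=x+m\sin\theta$ is conserved, and where $\cos\theta>0$,
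\[
\frac{dt}{dx}=q\,K_p,\qquad K_p(x)=\frac{p-x}{\sqrt{m^2-(p-x)^2}}.
\]
Let $I_p$ be the component of $\{x:|p-x|<m(x)\}$ containing $p$. The height gained across $I_p$ is
\[
\Delta(q,p)=\int_{I_p}q\,K_p\,dx.
\]

For $P\ge10$ we choose $m$ even and $P$-periodic, with the following properties:
\begin{itemize}
\item $m=(1+x^2)/2$ on $[-2,2]$, and $2P\le m\le3P$ on $[5/2,3]$;
\item $m'\ge0$ on $[0,P/2]$;
\item $m'=1$ at exactly one point of $(1,P/2)$, and $m''<0$ there.
\end{itemize}
The functions $G_\pm=x\pm m$ then have exactly one local minimum and one local maximum per period, all nondegenerate. On $[-2,2]$ we have $G_\pm=\pm(1\pm x)^2/2$. So $G_+$ has a local minimum at $-1$ and $G_-$ has a local maximum at $1$, with the same value $0$. The lines $x=\pm1$ solve \eqref{eq:ode} and bound the slab mentioned in the Introduction.

The next lemma is proved in the Appendix.

\begin{lem}\label{lem:q}
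For $P$ large there is a smooth $P$-periodic function $q_0\ge0$, positive on $[-1,-1/2]$ and vanishing near $x=1$, such that for all small $\sigma>0$,
\[
\Delta(q_0+\sigma,p)>0\qquad\text{for all }p\notin P\Z.
\]
\end{lem}

We take $q=q_0+\sigma$, where $\sigma\in(0,1)$ is small and is specified in Step 4 below. For small $p\ne0$ we have $G_+-p\le(1+x)^2$ on the interval $(-1+2\sqrt{|p|},-1/2)\subset I_p$, so $K_p$ is at least a constant times $1/(1+x)$ there. Hence, with $c_*>0$ independent of $\sigma$,
\begin{equation}\label{eq:log}
\int_{-1+2\sqrt{|p|}}^{-1/2}q_0K_p\,dx\ge c_*\log\frac1{|p|}.
\end{equation}

\subsection{Conclusion of the proof of Theorem \ref{thm:counter}}

We claim that $M=M_\e$ works for small $\e$. Suppose instead that $M_\e$ contains a hypersurface $\Sigma_\e$ of one of the two kinds in the theorem, for a sequence $\e\to0$.

\medskip
{\bf Step 1:} Reduction to graphs.

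Since $H_n(M_\e;\Z_2)=0$, each component of $\Sigma_\e$ bounds a bounded open set. In the almost embedded case one sees this by first pushing the component slightly along $-\nu$. The levels of $t$ are totally geodesic, so at a highest point the mean curvature with respect to the outer normal is nonnegative. We may therefore assume that $\Sigma_\e$ is connected and bounds a bounded $1$-domain $\Omega_\e$.

Reflections in the levels of $t$ are isometries. Alexandrov's method \cite{Alex}, which allows exterior self-contact, gives after a translation
\[
\Omega_\e=\{|t|<u(x,z)\},\qquad g(\nu,\partial_t)>0\ \text{ on }\Sigma_\e\cap\{t>0\}.
\]
The function $g(\nu,\partial_t)$ is a Jacobi field. So the lift of $\Omega_\e$ to $(\R^{n+1},g)$ is stable in $\{t>0\}$.

Extend $\nu$ from the upper graph independently of $t$. The extension has divergence $1$. For a compactly supported $\chi\ge0$, the divergence theorem gives, on the lifts,
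\begin{equation}\label{eq:calib}
\int_{\Sigma_\e\cap\{t>0\}}\chi\le\int_{\Omega_\e}(\chi+|\nabla\chi|)+\int_{\{t=0\}}\chi.
\end{equation}
Thus the area of the lifts in unit balls is uniformly bounded. By Lemma \ref{lem:compact} they subconverge smoothly in $\{t>0\}$. The same holds after translations centered at any points of height at least $1/2$. All such limits are $z$-invariant. They are therefore described by orbits of \eqref{eq:ode}, on which
\begin{equation}\label{eq:cos}
\cos\theta\ge0.
\end{equation}

\medskip
{\bf Step 2:} The leftmost point.

The minimum of $x$ on $\Sigma_\e$ is attained at $t=0$. After translations, and along a subsequence, the minimum points converge to $o=(0,x_0,0)$. The lifts converge to a varifold of bounded mean curvature, supported in $\{x\ge x_0\}$, whose density $\vartheta$ at $o$ is at least $1$.

A tangent cone at $o$ is stationary and lies in a half-space. Hence it is the boundary hyperplane, with multiplicity $\vartheta$. Rescaling \eqref{eq:calib}, we find that for $\chi$ supported in $\{t>0\}$, the integral of $\vartheta\chi$ over this hyperplane is at most the integral of $|\nabla\chi|$ over the half-space. Letting $\chi$ concentrate near the hyperplane gives $\vartheta\le1$. By Allard's theorem the convergence is smooth near $o$, with multiplicity one.

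The limit therefore contains the orbit $\Gamma$ of \eqref{eq:ode} starting from $x=x_0$, $t=0$, $\theta=\pi/2$, for as long as this orbit stays in $\{t>0\}$. Its first integral is $p=G_+(x_0)$. We go through the possibilities.

If $G_+'(x_0)<0$, then \eqref{eq:cos} fails at once. If $x_0$ is a local maximum of $G_+$, then $\Gamma$ is a vertical line with $m''(x_0)<0$. By \eqref{eq:area} it is unstable under slowly varying perturbations, which contradicts Step 1.

If $G_+'(x_0)>0$, then $x$ increases along $\Gamma$ towards the first point $x_1>x_0$ where $G_+=p$ or $G_-=p$. If $G_-(x_1)=p$, then $(x_0,x_1)=I_p$. Here $p\notin P\Z$, because $I_0=(-1,1)$ and $G_+'(-1)=0$. So $x_1$ is a simple root. The height first increases and then decreases to $\Delta(q,p)>0$, at which moment $\cos\theta$ changes sign. This contradicts \eqref{eq:cos}. If $x_1$ is a simple root of $G_+=p$, the height increases up to $x_1$ and we get the same contradiction. The only other possibility is that $x_1$ is a local minimum of $G_+$.

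After translating by a period, we are left with $p=0$ and two cases:
\begin{enumerate}
\item[(a)] $\Gamma$ is the line $x=-1$;
\item[(b)] $x_0<-2$, and $\Gamma$ approaches that line from the left as $t\to\infty$.
\end{enumerate}

\medskip
{\bf Step 3:} Following the sheet.

By Steps 1 and 2, the sheet of $\Sigma_\e$ which starts at the leftmost point is locally a small normal graph over the product of an arc of an orbit with the torus $\R^{n-1}/\e\Z^{n-1}$. It closes up over this torus because the convergence has multiplicity one. This description remains valid until the sheet comes back down to height $1$.

Let $\mathcal T$ be a cross-section of this tube, and let $\mu$ be its unit conormal in the direction of travel. The flux of the Killing field $\partial_t$ (see \cite{KKS}),
\[
p_\e=\e^{1-n}\Big(\int_{\mathcal T}g(\partial_t,\mu)+\int_{\mathcal T}x\,dz\Big),
\]
does not depend on $\mathcal T$. It equals $x+m\sin\theta+o(1)$, uniformly along the tube. In particular $p_\e\to0$.

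Let $[-l,l]$ be the component of $\{|x|\le m\}$ containing $0$. Along the tube $x$ increases, and $(x,\theta)$ stays close to the arc
\[
\{x+m\sin\theta=0,\ |\theta|\le\pi/2,\ |x|\le l\}.
\]
This arc consists of three pieces of orbits, joined at the rest points $(-1,\pi/2)$ and $(1,-\pi/2)$ of the $(x,\theta)$-system. Fix small neighborhoods of the rest points. Outside them the tube follows the three orbits, for a bounded length. From now on, constants may depend on $\sigma$ unless we say otherwise, but they do not depend on $\e$.

Since $\Sigma_\e$ is compact, the tube leaves the first neighborhood. It then follows the middle orbit, where it attains its maximal height $T=T_\e$. In both cases (a) and (b), $T\to\infty$. It enters the second neighborhood at height $T-O(1)$, going down.

On the third orbit $\cos\theta$ changes sign at $x=l$, after a bounded loss of height. By \eqref{eq:cos}, the tube cannot leave the second neighborhood above a certain fixed height. So, for some constant $T_0$, it is a graph
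\[
x=1+\omega(t,z),\qquad T_0\le t\le T-T_0,
\]
with $\omega$ small in $C^1$.

\medskip
{\bf Step 4:} Two incompatible estimates for the flux.

By \eqref{eq:area}, the linearization of the equation at the solution $x=\pm1$ is
\begin{equation}\label{eq:lin}
q(\pm1)^2\,\omega_{tt}+\kappa(\pm1)\,\Delta_z\omega-\omega=0.
\end{equation}
A graph $x=\pm1+\omega$ of mean curvature $1$ which is small in $C^1$ is small in $C^2$ in the interior, by elliptic estimates. So $\omega$ solves a homogeneous linear equation whose coefficients are as close as we wish to those of \eqref{eq:lin}, provided the neighborhoods in Step 3 are small.

Since $q(1)=\sigma$, the function $\cosh\frac{t-T/2}{2\sigma}$ is a supersolution for the graph found in Step 3. The maximum principle and interior estimates give $|\omega|+|\nabla\omega|\le Ce^{-T/(4\sigma)}$ at $t=T/2$. Computing the flux at this height, we get
\begin{equation}\label{eq:upper}
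|p_\e|\le Ce^{-T/(4\sigma)}.
\end{equation}

We now bound $|p_\e|$ from below. In case (a), the rising part of the tube and its mirror image form a graph $x=-1+\omega$ over $|t|\le T-O(1)$. Near both ends $\omega$ is bounded below by a positive constant. So $\omega>0$ by the maximum principle, and Harnack's inequality gives $\omega(0,\cdot)\ge C^{-1}e^{-C_1T}$. The rate $C_1$ is independent of $\sigma$, because $q_0(-1)>0$. At $t=0$ we have $\omega_t=0$. Writing $\langle\cdot\rangle$ for the mean in $z$, we obtain there
\[
p_\e=\big\langle x+m\sqrt{1+\kappa|\omega_z|^2}\big\rangle\ge\tfrac12\langle\omega^2\rangle\ge C^{-1}e^{-2C_1T}.
\]

In case (b), the tube contains a graph $t=u(x,z)$ over the whole slab $-1\le x\le-1/2$, with $u_x>0$. On this slab
\[
p_\e=x+m\langle S\rangle,\qquad S=\frac{u_x}{\sqrt{q^2+u_x^2+\kappa|u_z|^2}}\in(0,1).
\]
Taking $x=-1$ shows that $p_\e<0$. Moreover $u_x\ge qS/\sqrt{1-S^2}$, and the right side is convex in $S$. Jensen's inequality gives $\langle u_x\rangle\ge qK_{p_\e}$. By \eqref{eq:log}, $T\ge c_*\log(1/|p_\e|)$.

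In both cases $|p_\e|\ge C^{-1}e^{-C_2T}$, where $C_2=\max\{2C_1,1/c_*\}$ does not depend on $\sigma$. We fix $\sigma$ so small that Lemma \ref{lem:q} applies and $1/(4\sigma)>C_2$. Since $T\to\infty$, this contradicts \eqref{eq:upper}. \qed

\section{Appendix}

Here we prove Lemma \ref{lem:q}. By periodicity it suffices to consider $p\in(0,P)$. From the shape of $G_\pm$, the left endpoint of $I_p$ then lies in $(-1,5/2)$, and the right endpoint lies in $(P-5/2,P+1)$. Note that
\[
K_p=\frac{p-x}{\sqrt{(G_+-p)(p-G_-)}},\qquad(G_+-p)+(p-G_-)=2m.
\]
For $0<|p|<P$, the part of $I_p$ in $[-2,2]$ is given by $x>\sqrt{2p}-1$ if $p>0$, and by $x<1-\sqrt{-2p}$ if $p<0$. So for functions supported in $[-2,2]$, $\Delta(\cdot,p)$ does not depend on $P$.

Put
\[
(\beta_1,\dots,\beta_5)=\Big(0,\frac25,\frac9{10},\frac74,\frac72\Big),
\]
so that $\beta_{i+1}<G_+(\beta_i)$ for $i\le4$. Take smooth functions $q_1,\dots,q_4\ge0$ such that $q_1$ is positive exactly on $(-3/2,0)$, and $q_i$ is positive exactly on $(\beta_i-\frac1{10},\beta_i)$ for $i=2,3,4$. They have three properties.

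\begin{itemize}
\item $\Delta(q_i,p)\ge0$ for $p\ge\beta_i$, since $K_p\ge0$ for $x\le p$.
\item $\Delta(q_i,p)$ has a positive lower bound for $p\in[\beta_i,\beta_{i+1}]\setminus\{0\}$. Indeed, $I_p$ contains a fixed interval ending at $\beta_i$, on which $K_p\ge(\beta_i-x)/m$.
\item The negative part of the integral $\Delta(q_i,p)$ is bounded uniformly in $p$. Indeed, $|K_p|\le C(p-G_-)^{-1/2}$ for $x>p$, and $G_-'\ne0$ on the support of $q_i$.
\end{itemize}

Choose $\lambda_4,\lambda_3,\lambda_2,\lambda_1$ large, in this order. Then $\hat q=\sum\lambda_iq_i$ satisfies
\[
\Delta(\hat q,p)\ge1\ \text{ on }(0,7/2],\qquad\Delta(\hat q,p)\ge0\ \text{ on }[7/2,P),
\]
\[
\Delta(\hat q,p)\ge-C_0\ \text{ on }(-4,0),\qquad\Delta(\hat q,p)=0\ \text{ on }(-P,-4],
\]
with $C_0$ independent of $P$. As in \eqref{eq:log}, we also have $\Delta(\hat q,p)\ge C^{-1}\log(1/|p|)$ for small $p\ne0$.

Next take a smooth $q_5\ge0$, supported in $(5/2,3)$, with integral $P/6$. Since $2P\le m\le3P$ there,
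\[
\Delta(q_5,p)\ge-\frac12\ \text{ on }(0,3],\qquad\Delta(q_5,p)\ge\frac{p-3}{18}\ \text{ on }[3,P).
\]
Let $q_0$ be the $P$-periodic extension of $\hat q+q_5$. It is positive on $[-1,-1/2]$ and vanishes near $1$. For $p\in(0,P)$,
\[
\Delta(q_0,p)=\Delta(\hat q,p)+\Delta(q_5,p)+\Delta(\hat q,p-P).
\]
Fix $P$ with $(P-7)/18\ge C_0+1$. The right side is then at least $1/2$ on $(0,7/2]$, at least $1/36$ on $[7/2,P-4]$, and at least $1$ on $[P-4,P)$. Together with the logarithmic bound, this gives
\[
\Delta(q_0,p)\ge C^{-1}\Lambda(p),\qquad\Lambda(p)=1+\log^+\frac1{\operatorname{dist}(p,P\Z)}.
\]

On the other hand,
\[
|K_p|\le C\big(|G_+-p|^{-1/2}+|G_--p|^{-1/2}\big).
\]
On $[-1,P+1]$ the functions $G_\pm$ are Morse, and their only critical values in $[0,P]$ are $0$ and $P$. Hence $|\Delta(1,p)|\le C\Lambda(p)$. Since $\Delta(q_0+\sigma,p)=\Delta(q_0,p)+\sigma\Delta(1,p)$, the lemma follows. \qed

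\end{document}
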